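\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\title[Stability of minimal submanifolds in pinched manifolds]{Dimension-free pinching and the stability\\ of minimal submanifolds}
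\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed simply connected Riemannian $n$-manifold with sectional curvature in $[\delta,1]$ contains no stable minimal submanifold, current or varifold of dimension $1\le k\le(2\delta-1)n$, $k<n$. If $\delta\ge 5/7$, the same holds for all $k\le n/2$. If $\delta\ge1/2$, every closed minimal $k$-submanifold has Morse index at least $n-13k$.
\end{abstract}

\maketitle

\section{Introduction}

A closed minimal submanifold $\Sigma^k$ of a Riemannian manifold $M^n$ is \emph{stable} if the second variation of its volume is nonnegative. The round sphere contains no such submanifold \cite{Sim68}, nor any stable current or varifold \cite{LS73}. Lawson and Simons conjectured that this persists in every closed simply connected manifold with sectional curvature in $(\frac14,1]$. The complex submanifolds of complex projective space show that the interval cannot be closed.

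In this paper we call $M$ \emph{$\delta$-pinched} if it is closed, simply connected, and its sectional curvature satisfies $\delta\le K\le1$, where $\frac14<\delta\le1$. Franz and Trinca \cite{FT} treated metrics conformal to the round one, in a range of dimensions $k$ determined by the pinching. For arbitrary metrics, the constants of Howard \cite{How85} tend to $1$ as $n\to\infty$. We prove a theorem for arbitrary metrics in which the required pinching depends only on the ratio $k/n$.

\begin{theorem}\label{thm:main}
Let $M^n$ be $\delta$-pinched and let $1\le k\le n-1$. Assume that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $k\le(2\delta-1)n$, or
\item $\delta\ge\frac57$ and $k\le\frac n2$.
\end{enumerate}
Then $M$ contains no stable $k$-varifold. In particular, it contains no closed immersed stable minimal $k$-submanifold and no stable integral $k$-current.
\end{theorem}

In high codimension a weaker pinching is enough, and almost all of the $n-k$ unstable directions found by Simons in the round sphere survive. Under a bound on the full curvature tensor we reach the conjectured constant $\frac14$. To state this, let $\Lambda$ be the maximum of the Hilbert--Schmidt norm of the endomorphism $R(X,Y)$ over all orthonormal pairs $X,Y\in TM$.

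\begin{theorem}\label{thm:index}
Let $\mu$ be a stationary $k$-varifold, for instance a closed minimal $k$-submanifold, in a $\delta$-pinched manifold $M^n$. Its Morse index satisfies the following bounds, where $C(\delta)$ depends only on $\delta$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item If $\delta\ge\frac23$, then $\ind\mu\ge n+1-3k$. If $\delta\ge\frac12$, then $\ind\mu\ge n-13k$.
\item If $\delta>(\sqrt{153}-5)/16=0.4605\ldots$, then $\ind\mu\ge n-C(\delta)k$.
\item For every $\delta>\frac14$, we have $\ind\mu\ge n-C(\delta)(k+\Lambda^2)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Pinching alone gives $\Lambda^2=O(n)$, and this order is attained by complex projective space. Part (c) thus confirms the Lawson--Simons conjecture for $k\le c(\delta)n$ unless $\Lambda^2\ge c(\delta)n$. For pinched conformal spheres and pinched Euclidean hypersurfaces the curvature operator is diagonal in a basis $e_i\wedge e_j$, so that $\Lambda^2\le2$.
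\end{remark}

Our last result holds in every codimension. It shows that a stable submanifold outside the range of Theorem~\ref{thm:main} would have to be strongly curved.

\begin{theorem}\label{thm:A}
Let $M^n$ be $\delta$-pinched with $\delta\ge\frac57$. If $\Sigma^k$, $1\le k\le n-1$, is a closed immersed stable minimal submanifold with second fundamental form $A$, then
\[
(1-\delta)^2\max_\Sigma|A|^2\ge\frac{k(n-k)}{41}.
\]
\end{theorem}

\subsection{Previous results}

The earlier work can be grouped by the assumptions it makes.
\begin{itemize}
\item \emph{General metrics.} Howard and Wei \cite{HW15} excluded stable currents for metrics $C^2$-close to the round one. Howard \cite{How85} found constants $\delta(n,k)<1$ for which $\delta(n,k)$-pinched manifolds contain no stable $k$-varifolds. These constants tend to $1$ with $n$, even if $k$ is fixed (see \cite[Section 1.1]{FT}). The constants recently obtained by this method for Yang--Mills connections also depend on the dimension \cite{HanWen}.
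\item \emph{Surfaces.} Minimal two-spheres in strictly $\frac14$-pinched manifolds are unstable by Aminov \cite{Ami76}, and their index grows linearly with $n$ by Micallef and Moore \cite{MM88}. Okayasu treated higher genus with a constant depending on the genus \cite{Oka89}. He also excluded nonconstant stable harmonic maps with a constant close to $0.83$, independent of $n$ \cite{Oka88}.
\item \emph{Special metrics.} The conjecture is known for hypersurfaces of Euclidean space (see \cite{HuWei03} and its references). For conformal spheres, the range $2\le k\le n-\delta^{-1}$ of \cite{FT} was extended to $2\le k\le n-2$ by Chen \cite{Chen}, who needs only nonnegative curvature.
\end{itemize}

\begin{remark}
Shen and Xu \cite{SX00} stated that $\delta=0.77$ suffices for all $n$ and $k$. Franz and Trinca report that they could not verify an identity on which that proof rests, and we do not use the statement. Apart from it, we know of no earlier result for arbitrary metrics and $k\ge3$ with a constant independent of $n$. For $k\le n/2$, Theorem~\ref{thm:main} gives a constant smaller than $0.77$. We do not recover the claim of \cite{SX00} in small codimension.
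\end{remark}

\subsection{Heuristics and what remains open}

We do not prove the Lawson--Simons conjecture. Our argument falls short of it in two places.

The first is tangential. For the constant vector fields of the round sphere, the divergence terms in the traced second variation add up to $k(k-1)$, and the curvature of the tangent planes cancels them exactly. Under pinching an error of size $(1-\delta)k(k-1)$ remains. It has to be absorbed by the mixed curvature, which is at least $\delta k(n-k)$. This is why we need a codimension comparable to $(1-\delta)n$.

The second is holonomy. Parallel transport may rotate almost all normal directions at once, and this accounts for the gap between $\frac14$ and $0.4605\ldots$ in Theorem~\ref{thm:index}.

Note also that our pinching is global, because we use the injectivity radius estimate. The pinching in \cite{FT} is pointwise, so the theorem proved there is not a special case of ours.

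\subsection{Idea of the proof and structure of the paper}

The constant vector fields of the round sphere are parallel sections of a flat connection on $TS^n\oplus\R$. The same connection is defined on $TM\oplus\R$, where its curvature is small. This device comes from the work of Ruh and of Grove--Karcher--Ruh on the sphere theorem \cite{Ruh71,GKR74}, and Okayasu \cite{Oka88} applied it to stability questions. We do not look for a global trivialization. We transport a frame radially from a single point $p$ and multiply it by $\cos(r/2)$, where $r$ is the distance from $p$.

The trace of the second variation over these fields contains two errors. One comes from the cutoff. The other comes from the holonomy and is governed by the integral of the length of a Jacobi field. The main new ingredient is a Hessian comparison inequality for $\cos r$ whose remainder consists of exactly these two quantities (Proposition~\ref{prop:hess}). It is an identity on the round sphere. Stationarity makes the integral of the Hessian vanish, and so both errors are bounded at once. The function $\cos r$ is also the basis of Howard's argument \cite{How85}, but he averages over $p$ and compares volumes. We take no such average, and our constants do not degenerate with $n$.

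Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:comparison} contains the curvature estimates and the Hessian inequality. In Section~\ref{sec:second} we construct the test fields and estimate the traces, and in Section~\ref{sec:proofs} we prove the three theorems.

\section{Setting and notation}\label{sec:notation}

Throughout, $M^n$ is $\delta$-pinched and $1\le k\le n-1$. We set
\[
\eps=1-\delta,\qquad
\lambda=\begin{cases}(4\delta-1)/3&\text{if }\delta\ge\frac38,\\ \delta-\frac14&\text{if }\frac14<\delta<\frac38.\end{cases}
\]
We use the following conventions.
\begin{itemize}
\item $R(X,Y)=\nabla_X\nabla_Y-\nabla_Y\nabla_X-\nabla_{[X,Y]}$. The curvature tensor of the unit sphere is $R_1(X,Y)Z=\scal YZX-\scal XZY$.
\item For an endomorphism $T$, $\|T\|$ is the operator norm and $|T|_\HS$ is the Hilbert--Schmidt norm.
\item Given a $k$-plane $P\subset T_xM$, $e_1,\dots,e_n$ is an orthonormal basis of $T_xM$ whose first $k$ vectors span $P$. The indices range over $1\le i,j\le k$, $\ k<l\le n$ and $1\le c\le n$. The projection of a gradient $\nabla f$ to $P$ is $\nabla^Pf$.
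\item A \emph{$k$-varifold} is a nonzero finite Radon measure $\mu$ on the bundle of $k$-planes of $M$. It is \emph{stationary} if $\int\dv_PV\,d\mu=0$ for every smooth vector field $V$, where $\dv_PV=\sum_i\scal{\nabla_{e_i}V}{e_i}$.
\end{itemize}

If $\mu$ is stationary, the second derivative of its mass along the flow of $V$ is $Q(V)=\int q_P(V)\,d\mu$, where
\begin{equation}\label{eq:q}
q_P(V)=\sum_{i,l}V_{il}^2+\sum_{i\ne j}\bigl(V_{ii}V_{jj}-V_{ij}V_{ji}\bigr)-\sum_i\scal{R(V,e_i)e_i}{V},
\qquad V_{ic}=\scal{\nabla_{e_i}V}{e_c};
\end{equation}
see \cite{LS73,HW15}. The further term $\dv_P\nabla_VV$ integrates to zero and has been dropped. The \emph{index} $\ind\mu$ is the supremum of the dimensions of the spaces of vector fields on which $Q$ is negative definite. We call $\mu$ \emph{stable} if it is stationary and has index zero. A stable integral current induces a stable varifold.

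If $\mu$ is induced by a closed immersed minimal submanifold $\Sigma$, then $Q$ is the usual second variation of the normal part:
\begin{equation}\label{eq:jacobi}
Q(V)=\int_\Sigma|\nabla^\perp V^\perp|^2-|\scal{A}{V^\perp}|^2-\sum_i\scal{R(V^\perp,e_i)e_i}{V^\perp}.
\end{equation}
Hence the Morse index of $\Sigma$ is at least $\ind\mu$.

By Klingenberg's theorem \cite{Kli61,KS80}, a closed simply connected manifold with $\frac14<K\le1$ has injectivity radius at least $\pi$. We fix $p\in M$ and use the following notation.
\begin{itemize}
\item $r$ is the distance from $p$, $U=\{r<\pi\}$, and $f=\cos(r/2)$. The function $f$ is smooth and positive on $U$.
\item For $x\in U\setminus\{p\}$, $\gamma\colon[0,r]\to M$ is the unit speed minimizing geodesic from $p$ to $x$.
\item For $X\in T_xM$, $X'$ is the component of $X$ orthogonal to $\gamma'(r)$, and $J_X$ is the Jacobi field along $\gamma$ with $J_X(0)=0$ and $J_X(r)=X'$. We put
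\[
L(X)=\int_0^r|J_X(s)|\,ds,\qquad \ell(P)=\max\sum_iL(e_i)^2,
\]
where the maximum is over the orthonormal bases of $P$. At $p$ we set $L=0$. Both $L$ and $\ell$ are continuous.
\end{itemize}

\section{Preliminaries in comparison geometry}\label{sec:comparison}

Since $K\le1$, Rauch's theorem says that $|J_X(s)|/\sin s$ is nondecreasing. Therefore
\begin{equation}\label{eq:rauch}
\sin r\,|J_X'(0)|\le|X'|,\qquad L(X)\le\tan(r/2)\,|X'|.
\end{equation}
The eigenvalues of $\Hess r$ on $\gamma'(r)^\perp$ lie in $[\cot r,1/r]$. Thus $fL$ and $f\Hess f$ are bounded on unit vectors over $U$.

The next lemma is a consequence of Berger's curvature estimate \cite{Ber60,Kar70}, whose proof we include.

\begin{lemma}\label{lem:berger}
Let $X,Y\in T_xM$ be orthonormal and let $T=(R-R_1)(X,Y)$. Then $\|T\|\le\frac76\eps$, and all but at most two singular values of $T$ are at most $\frac23\eps$. Moreover, $|T|_\HS^2\le\Lambda^2+2$.
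\end{lemma}

\begin{proof}
The tensor $R_0=R-\frac{1+\delta}2R_1$ has sectional curvature in $[-\eps/2,\eps/2]$. Hence the symmetric operator $R_0(\cdot,Z)Z$ has norm at most $\frac\eps2|Z|^2$. The first Bianchi identity gives
\begin{align*}
6R_0(X,Y)Z={}&R_0(X,Y+Z)(Y+Z)-R_0(X,Y-Z)(Y-Z)\\
&-R_0(Y,X+Z)(X+Z)+R_0(Y,X-Z)(X-Z).
\end{align*}
For $|Z|=1$ the right-hand side has norm at most $\frac\eps2(4+4)$, so $\|R_0(X,Y)\|\le\frac23\eps$. As $T=R_0(X,Y)-\frac\eps2R_1(X,Y)$, we get $\|T\|\le\frac76\eps$.

The compression of $R_1(X,Y)$ to the hyperplane $X^\perp$ is zero. So the compression of the Hermitian operator $\sqrt{-1}\,T$ to that hyperplane has its eigenvalues in $[-\frac23\eps,\frac23\eps]$. By Cauchy interlacing, $\sqrt{-1}\,T$ has at most one eigenvalue on each side of this interval.

Finally, $|T|_\HS^2=|R(X,Y)|_\HS^2-4K(X,Y)+2\le\Lambda^2+2$.
\end{proof}

We now come to the Hessian inequality.

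\begin{proposition}\label{prop:hess}
For every $x\in U$ and $X\in T_xM$,
\begin{equation}\label{eq:hess}
\Hess(-\cos r)(X,X)\le f^2|X|^2-4(Xf)^2-\lambda f^2L(X)^2.
\end{equation}
\end{proposition}

\begin{proof}
At $p$ both sides equal $|X|^2$, so let $0<r<\pi$ and put $t=\tan(r/2)$. We have
\[
\Hess(-\cos r)=\cos r\,dr^2+2tf^2\Hess r,\qquad \cos r\,dr^2=f^2dr^2-4\,df^2,
\]
where $df^2=df\otimes df$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\lambda L^2\le1-2tS,\qquad\text{where }L=L(X),\quad S=\Hess r(X,X),
\end{equation}
for every unit vector $X$ orthogonal to $\gamma'(r)$.

\emph{Step 1: comparison with a test field.}
Let $I$ be the index form of $\gamma$ and $J=J_X$, so that $S=I(J,J)$. Take a smooth function $y\ge0$ on $[0,r]$ with $y(0)=0$ and $y(r)=1$. Let $Y$ be the product of $y$ and the parallel extension of $X$, and let $W=Y-J$. Since $W$ vanishes at both endpoints, $I(J,W)=0$, and hence $S=I(Y,Y)-I(W,W)$.

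Put $w=|W|$ and $\omega=\int_0^rw$. The form $I_1(w,w)=\int_0^r(w'^2-w^2)$ is positive definite on $H^1_0(0,r)$ because $r<\pi$, and $K\le1$ gives $I(W,W)\ge I_1(w,w)$. The function
\[
w_0(s)=\frac{\cos(s-r/2)}{\cos(r/2)}-1
\]
vanishes at both endpoints and solves $-w_0''-w_0=1$. Thus $I_1(w,w_0)=\omega$ and $I_1(w_0,w_0)=\int_0^r w_0=2t-r$. By the Cauchy--Schwarz inequality, $I_1(w,w)\ge\omega^2/(2t-r)$. Using $K\ge\delta$ to bound $I(Y,Y)$, we obtain
\[
\frac1{2t}-S\ge d+\frac{\omega^2}{2t-r},\qquad\text{where }d=\frac1{2t}-\int_0^r(y'^2-\delta y^2).
\]
Also $L\le\int_0^r y+\omega$. If $d>0$, another application of Cauchy--Schwarz yields
\begin{equation}\label{eq:step1}
L^2\le\Bigl(\frac1{2t}-S\Bigr)\Bigl(\frac1d\Bigl(\int_0^ry\Bigr)^2+2t-r\Bigr).
\end{equation}
It remains to choose $y$ so that the last factor is at most $2t/\lambda$.

\emph{Step 2: the case $\delta<\frac38$.}
Take $y=\sin(s/2)/\sin(r/2)$. Then $\int(y'^2-y^2/4)=1/(2t)$, so $d=\lambda\int y^2\ge\lambda(\int y)^2/r$. The last factor in \eqref{eq:step1} is at most $r/\lambda+2t-r\le2t/\lambda$.

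\emph{Step 3: the case $\delta\ge\frac38$.}
Take
\[
y(s)=\frac12\Bigl(1+\frac{\sin(s-r/2)}{\sin(r/2)}\Bigr).
\]
Then $y''+y=\frac12$, $\int y=r/2$ and $y'(r)=1/(2t)$. Integration by parts gives $\int(y'^2-y^2)=\frac1{2t}-\frac r4$. Write $\alpha=r/2$ and $\rho=\alpha\cot\alpha=r/(2t)\in(0,1)$. Then $\int y^2=\nu r$ with
\[
\nu=\frac14+\frac{r-\sin r}{8r\sin^2\alpha}=\frac38-\frac{\rho(1-\rho)}{8\alpha^2}\le\frac{9-\rho}{24},
\]
where we used $1-\alpha\cot\alpha\ge\alpha^2/3$. Hence $d=\frac r4(1-4\eps\nu)$, which is positive because $4\eps\le\frac52$ and $\nu\le\frac38$. The last factor in \eqref{eq:step1} equals
\[
2t\Bigl(1+\frac{4\eps\nu\rho}{1-4\eps\nu}\Bigr).
\]
Since $\lambda=1-\frac43\eps$, this is at most $2t/\lambda$ provided that $3\nu\rho\lambda\le1-4\eps\nu$, that is, $\nu\bigl(3\rho+4\eps(1-\rho)\bigr)\le1$. And indeed
\[
\nu\bigl(3\rho+4\eps(1-\rho)\bigr)\le\frac{9-\rho}{24}\cdot\frac{5+\rho}2=1-\frac{(1-\rho)(3-\rho)}{48}\le1.\qedhere
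\]
\end{proof}

\begin{remark}
On the unit sphere $\lambda=1$, $L=t$ and $1-2t\cot r=t^2$, so \eqref{eq:hess} is an equality.
\end{remark}

\section{Second variation along the transplanted constant vector fields}\label{sec:second}

\subsection{The vector fields}

Let $\cE=TM\oplus\R\xi$, where $\xi$ is a unit section orthogonal to $TM$. We give $\cE$ the metric connection
\[
D_XY=\nabla_XY-\scal XY\xi,\qquad D_X\xi=X.
\]
Its curvature $R^D$ equals $R-R_1$ on $TM$ and annihilates $\xi$.

For $v\in\cE_p$, let $s_v$ be the section of $\cE$ over $U$ obtained by $D$-parallel transport of $v$ along the geodesics from $p$. Let $V_v$ be its component in $TM$. On the unit sphere, $\cE$ is the trivial bundle with fibre $\R^{n+1}$ and $V_v$ is the tangential part of the constant vector $v$.

The map $v\mapsto s_v(x)$ is an isometry from $\cE_p$ to $\cE_x$. So there are skew-symmetric endomorphisms $B_X$ of $\cE_x$, linear in $X\in T_xM$, such that $D_Xs_v=B_Xs_v$ for all $v$.

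\begin{lemma}\label{lem:B}
Let $x\in U$ and $X\in T_xM$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\|B_X\|\le\frac76\eps L(X)$.
\item If $\Pi$ is an orthogonal projection of $\cE_x$ of rank $m$, then $|B_X\Pi|_\HS^2\le h_mL(X)^2$, where
\[
h_m=\min\Bigl\{\eps^2\Bigl(\frac{4m}9+\frac{11}6\Bigr),\ \Lambda^2+2\Bigr\}.
\]
\item $\scal\xi{B_XX}\le0$. In particular, $|\xi+B_XX|^2\le1+\frac{49}{36}\eps^2L(X)^2$ if $|X|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $B=0$ at $p$, so let $x\neq p$. Since $B_{\gamma'}=0$, we have $B_X=B_{X'}$. Take a variation $\gamma_\tau$ of $\gamma$ through unit speed geodesics from $p$, with variation field $J=J_X$. Along it $D_ss_v=0$, so $D_sD_\tau s_v=R^D(\gamma',J)s_v$, and $D_\tau s_v=0$ at $s=0$. Identifying the fibres of $\cE$ along $\gamma$ by $D$-parallel transport, we get
\begin{equation}\label{eq:hol}
B_X=\int_0^rR^D(\gamma',J)\,ds.
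\end{equation}

Part (i) now follows from Lemma~\ref{lem:berger}. For $T$ as in that lemma, extended by zero on $\xi$, the quantity $|T\Pi|_\HS^2$ is at most the sum of the squares of the $m$ largest singular values. This sum is at most
\[
\frac49\eps^2m+2\Bigl(\frac{49}{36}-\frac49\Bigr)\eps^2=\eps^2\Bigl(\frac{4m}9+\frac{11}6\Bigr),
\]
and it is also at most $\Lambda^2+2$. Part (ii) follows from \eqref{eq:hol} and the triangle inequality.

For (iii), note that the $D$-parallel section along $\gamma$ with value $\xi$ at $x$ is $\cos(r-s)\xi+\sin(r-s)\gamma'$. The one with value $X$ is the $\nabla$-parallel field $X'(s)$ plus a combination of $\gamma'$ and $\xi$. By the Jacobi equation, $R^D(\gamma',J)\gamma'=J''+J$, which is orthogonal to $\gamma'$ and $\xi$. Hence
\[
\scal{B_X\xi}{X}=\int_0^r\sin(r-s)\scal{J''+J}{X'(s)}\,ds=|X'|^2-\sin r\,\scal{J'(0)}{X'(0)}.
\]
This is nonnegative by \eqref{eq:rauch}, and $B_X$ is skew-symmetric.
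\end{proof}

Our test fields are $W_v=fV_v$. From the definition of $D$ we have $\scal{\nabla_XV_v}Y=\scal{D_Xs_v}{Y}-\scal{s_v}\xi\scal XY$. Writing $f_i=e_i(f)$ and $B_i=B_{e_i}$, we obtain
\begin{equation}\label{eq:b}
\scal{\nabla_{e_i}W_v}{e_c}=\scal{s_v}{b_{ic}},\qquad b_{ic}=f_ie_c-f\bigl(B_ie_c+\delta_{ic}\,\xi\bigr)\in\cE_x,
\end{equation}
where $\delta_{ic}$ is the Kronecker symbol.

\subsection{The consequence of stationarity}

From now on $\mu$ is a stationary $k$-varifold and $p$ lies in the projection of its support to $M$. All integrals are taken over the planes based at points of $U$. We set
\[
Q_p(v)=\int q_P(W_v)\,d\mu,\qquad
\cF=\int|\nabla^Pf|^2d\mu,\qquad\cG=\int f^2\ell(P)\,d\mu,\qquad\cM=\int f^2d\mu.
\]
These integrals are finite because $fL$ is bounded, and $\cM>0$.

\begin{proposition}\label{prop:stat}
The quadratic form $Q_p$ on $\cE_p$ has at most $\ind\mu$ negative eigenvalues. Moreover,
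\begin{equation}\label{eq:budget}
4\cF+\lambda\cG\le k\cM.
\end{equation}
\end{proposition}

\begin{proof}
Choose smooth functions $\chi_N$ on $[0,1]$ that vanish near $0$, with $0\le\chi_N'\le1$ and $\chi_N'\to1$ pointwise on $(0,1]$. Then $0\le\chi_N(f)\le f$ and $\chi_N(f)\to f$. The fields $\chi_N(f)V_v$ and $\chi_N(f)\nabla f$ are smooth with compact support in $U$. Their covariant derivatives are bounded independently of $N$, since $fB$ and $f\Hess f$ are bounded.

By dominated convergence, $Q(\chi_N(f)V_v)\to Q_p(v)$. If $Q_p$ is negative definite on a subspace of $\cE_p$, then so is $v\mapsto Q(\chi_N(f)V_v)$ for large $N$. This proves the first claim.

Testing stationarity with $\chi_N(f)\nabla f$ and passing to the limit gives $\int\dv_P(f\nabla f)\,d\mu=0$. As $\nabla\cos r=4f\nabla f$, this says that $\int\tr_P\Hess(-\cos r)\,d\mu=0$. Summing \eqref{eq:hess} over a basis of $P$ that realizes $\ell(P)$, and integrating, gives \eqref{eq:budget}.
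\end{proof}

\subsection{The traces}

For $1\le m\le n+1$ put
\[
a_m=\delta(m-2)-(k-1),\qquad H_m=h_m+\frac{49}{36}\eps^2(k-1).
\]
In particular,
\begin{equation}\label{eq:H}
H_m\le\frac{\eps^2}{36}\,(16m+49k+17).
\end{equation}

\begin{theorem}\label{thm:trace}
For every subspace $\cW\subset\cE_p$ of dimension $m$,
\begin{equation}\label{eq:partial}
\tr_\cW Q_p\le(m+k-1)\cF+H_m\cG-ka_m\cM.
\end{equation}
The full trace satisfies
\begin{equation}\label{eq:full}
\tr Q_p\le(n-k)\cF+\frac{14}3\eps\sqrt{(k-1)\cF\cG}+H_n\cG-ka_{n+1}\cM.
\end{equation}
\end{theorem}

\begin{proof}
Let $v_1,\dots,v_m$ be an orthonormal basis of $\cW$. Fix $x\in U$ and a $k$-plane $P\subset T_xM$, and let $\Pi$ be the orthogonal projection of $\cE_x$ onto the span of the $s_{v_\alpha}(x)$. For each $i$,
\[
\sum_\alpha\scal{R(V_{v_\alpha},e_i)e_i}{V_{v_\alpha}}\ge\delta\bigl(m-|\Pi\xi|^2-|\Pi e_i|^2\bigr)\ge\delta(m-2).
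\]
So \eqref{eq:q} and \eqref{eq:b} give
\begin{equation}\label{eq:pointwise}
\sum_\alpha q_P(W_{v_\alpha})\le\sum_{i,l}|\Pi b_{il}|^2+\sum_{i\ne j}\bigl(\scal{\Pi b_{ii}}{\Pi b_{jj}}-\scal{\Pi b_{ij}}{\Pi b_{ji}}\bigr)-\delta k(m-2)f^2.
\end{equation}

\emph{Proof of \eqref{eq:partial}.}
By the inequality $2|\scal bb'|\le|b|^2+|b'|^2$, the two sums in \eqref{eq:pointwise} add up to at most
\[
\sum_i\Bigl(\sum_{c\ne i}|\Pi b_{ic}|^2+(k-1)|b_{ii}|^2\Bigr).
\]
For $c\ne i$ we have $b_{ic}=(f_i-fB_i)e_c$. Since $B_i$ is skew-symmetric, $\tr(\Pi B_i)=0$, and Lemma~\ref{lem:B}(ii) gives
\[
\sum_{c\ne i}|\Pi b_{ic}|^2\le|\Pi(f_i-fB_i)|_\HS^2=mf_i^2+f^2|B_i\Pi|_\HS^2\le mf_i^2+h_mf^2L(e_i)^2.
\]
The vector $e_i$ is orthogonal to $\xi$ and to $B_ie_i$. Hence Lemma~\ref{lem:B}(iii) gives
\[
|b_{ii}|^2=f_i^2+f^2|\xi+B_ie_i|^2\le f_i^2+f^2\Bigl(1+\frac{49}{36}\eps^2L(e_i)^2\Bigr).
\]
Summing over $i$ and integrating, we obtain \eqref{eq:partial}.

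\emph{Proof of \eqref{eq:full}.}
Now $m=n+1$ and $\Pi$ is the identity, so we can compute the terms containing $\nabla f$ exactly. By skew-symmetry, $|b_{il}|^2=f_i^2+f^2|B_ie_l|^2$, and for $i\ne j$,
\begin{align*}
\scal{b_{ii}}{b_{jj}}-\scal{b_{ij}}{b_{ji}}={}&-2ff_i\scal{e_i}{B_je_j}-2ff_j\scal{e_j}{B_ie_i}\\
&+f^2\bigl(\scal{\xi+B_ie_i}{\xi+B_je_j}-\scal{B_ie_j}{B_je_i}\bigr).
\end{align*}
Choose the basis of $P$ so that $f_i=0$ for $i\ge2$. By Lemma~\ref{lem:B}(i), the terms linear in $\nabla f$ add up to
\[
-4ff_1\sum_{j\ge2}\scal{e_1}{B_je_j}\le\frac{14}3\eps\,f\,|\nabla^Pf|\sqrt{(k-1)\ell(P)}.
\]
The terms quadratic in $\nabla f$ add up to $(n-k)|\nabla^Pf|^2$. The remaining terms of the two sums are at most
\[
f^2\sum_i\Bigl(\sum_{c\ne i}|B_ie_c|^2+(k-1)|\xi+B_ie_i|^2\Bigr)\le f^2\bigl(H_n\ell(P)+k(k-1)\bigr).
\]
Here we used Lemma~\ref{lem:B}(iii), and Lemma~\ref{lem:B}(ii) for the projection onto $T_xM$. Integration and the Cauchy--Schwarz inequality give \eqref{eq:full}.
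\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Both bounds in Theorem~\ref{thm:trace} have the form $\Phi(\cF,\cG)-ka\cM$ with $\Phi(0,0)=0$. Such a quantity is negative if $a>0$ and
\begin{equation}\label{eq:principle}
\Phi(F,G)<a(4F+\lambda G)\qquad\text{for all }F,G\ge0\text{ that are not both zero.}
\end{equation}
This follows from \eqref{eq:budget} when $(\cF,\cG)\ne(0,0)$, and from $\cM>0$ otherwise. We will also use that a $\delta$-pinched manifold is $\delta'$-pinched for every $\delta'\in(\frac14,\delta]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be a stationary $k$-varifold. Put $a=a_{n+1}=\delta(n-1)-(k-1)$ and
\[
\sigma=4a-(n-k),\qquad\tau=\lambda a-\frac{\eps^2}{36}(16n+49k+17).
\]
By \eqref{eq:H}, condition \eqref{eq:principle} holds for the bound \eqref{eq:full} as soon as
\begin{equation}\label{eq:criterion}
\sigma>0,\qquad\tau>0,\qquad\sigma\tau>\frac{49}9\eps^2(k-1).
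\end{equation}
In that case $a>0$ and $\tr Q_p<0$, so $\mu$ is unstable by Proposition~\ref{prop:stat}. We check \eqref{eq:criterion} in the two cases.

(a) We may assume that $\delta=(n+k)/(2n)$, which exceeds $\frac12$. Then
\[
\eps=\frac{n-k}{2n},\qquad\lambda=\frac{n+2k}{3n},\qquad a=(n+1)\eps,\qquad\sigma=(2n+4)\eps,
\]
and
\[
\tau=\frac\eps{72n}\bigl(24(n+1)(n+2k)-(n-k)(16n+49k+17)\bigr)
=\frac\eps{72n}\bigl(8n^2+15nk+49k^2+7n+65k\bigr).
\]
Hence $\sigma\tau>\frac{49}{36}\eps^2k^2\ge\frac{49}9\eps^2(k-1)$.

(b) We may assume that $\delta=\frac57$, so that $\eps=\frac27$ and $\lambda=\frac{13}{21}$. For $n\ge2k$,
\[
\sigma=\frac{13n-21k+8}7\ge\frac{5k+8}7,\qquad\tau=\frac{179n-322k+61}{441}\ge\frac{36k+61}{441}.
\]
The last inequality in \eqref{eq:criterion} therefore follows from $(5k+8)(36k+61)>1372(k-1)$. This reads $180k^2-779k+1860>0$, which holds because the discriminant is negative.
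\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Suppose that a positive integer $m\le n+1$ satisfies
\begin{equation}\label{eq:m}
4a_m>m+k-1\qquad\text{and}\qquad\lambda a_m>H_m.
\end{equation}
By \eqref{eq:partial} and \eqref{eq:principle}, $Q_p$ has negative trace on every $m$-dimensional subspace of $\cE_p$. In particular its $m$-th largest eigenvalue is negative. Since $\dim\cE_p=n+1$, Proposition~\ref{prop:stat} gives
\[
\ind\mu\ge n+2-m.
\]
This bound is trivial for $m>n+1$. So it suffices to find a positive integer $m$ of the right size that satisfies the numerical inequalities \eqref{eq:m}.

(a) For $\delta=\frac23$ take $m=3k+1$. Then $a_m=k+\frac13$, so $4a_m>4k=m+k-1$. By \eqref{eq:H},
\[
\lambda a_m=\frac{180k+60}{324}>\frac{97k+33}{324}\ge H_m.
\]
For $\delta=\frac12$ take $m=13k+2$. Then $a_m=\frac{11}2k+1$, so $4a_m>14k+1=m+k-1$, and
\[
\lambda a_m=\frac{264k+48}{144}>\frac{257k+49}{144}\ge H_m.
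\]

(b) The assumption means that $8\delta^2+5\delta-4>0$, or equivalently $\lambda\delta>\frac49\eps^2$. Take $m=Ck$ with $C$ a positive integer. Then $a_m\ge(\delta C-2)k$ and $H_m\le\eps^2(\frac49C+2)k$. As $4\delta>1$, both inequalities in \eqref{eq:m} hold once $C$ is large in terms of $\delta$.

(c) Take $m=\lceil C(k+\Lambda^2)\rceil$. Then
\[
a_m\ge\Bigl(\delta-\frac2C\Bigr)m,\qquad m+k-1\le\Bigl(1+\frac1C\Bigr)m,\qquad H_m\le\Lambda^2+2k\le\frac{2m}C.
\]
Since $4\delta>1$ and $\lambda>0$, condition \eqref{eq:m} again holds once $C$ is large in terms of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mu$ be the varifold induced by $\Sigma$. The limiting argument of Proposition~\ref{prop:stat} allows us to compute $Q_p(v)$ from \eqref{eq:jacobi}. Write $A^l_{ij}=\scal{A(e_i,e_j)}{e_l}$. By \eqref{eq:b},
\[
\scal{\nabla^\perp_{e_i}W_v^\perp}{e_l}=\Bigl\langle s_v,\ b_{il}-f\sum_jA^l_{ij}e_j\Bigr\rangle.
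\]
We sum \eqref{eq:jacobi} over an orthonormal basis of $\cE_p$. The two terms $f^2|A|^2$ cancel, and stability gives
\[
0\le\tr Q_p\le\int(n-k)|\nabla^Pf|^2+f^2\sum_{i,l}|B_ie_l|^2+2f^2\sum_{i,j,l}A^l_{ij}\scal{B_ie_l}{e_j}-\delta k(n-k)f^2\,d\mu.
\]
Put $\alpha^2=\int f^2|A|^2d\mu$ and $\beta^2=\frac{49}{36}\eps^2(n-k)\cG$. By Lemma~\ref{lem:B}(i) and the Cauchy--Schwarz inequality,
\[
\delta k(n-k)\cM\le(n-k)\cF+\beta^2+2\alpha\beta.
\]
For $\delta\ge\frac57$ we have $\frac{49}{36}\eps^2\le\frac19\le\frac\lambda4$. So \eqref{eq:budget} gives $(n-k)\cF+\beta^2\le\frac14k(n-k)\cM$, and therefore
\[
2\alpha\beta\ge\Bigl(\delta-\frac14\Bigr)k(n-k)\cM=\frac34\lambda k(n-k)\cM.
\]
On the other hand, \eqref{eq:budget} also gives $\beta^2\le\frac{49}{36}\eps^2k(n-k)\cM/\lambda$. Combining the two bounds,
\[
\eps^2\cM\max_\Sigma|A|^2\ge\eps^2\alpha^2\ge\frac{81}{784}\lambda^3k(n-k)\cM.
\]
Since $\lambda\ge\frac{13}{21}$ and $\frac{81}{784}\bigl(\frac{13}{21}\bigr)^3>\frac1{41}$, the theorem follows.
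\end{proof}

\begin{thebibliography}{99}

\bibitem{Ami76} Ju.~A. Aminov, \emph{On the instability of a minimal surface in an $n$-dimensional Riemannian space of positive curvature}, Math. USSR-Sb. \textbf{29} (1976), 359--375.

\bibitem{Ber60} M. Berger, \emph{Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees}, Bull. Soc. Math. France \textbf{88} (1960), 57--71.

\bibitem{Chen} H. Chen, \emph{A conformal invariant and its application to the nonexistence of minimal submanifolds}, arXiv:2310.09724.

\bibitem{FT} G. Franz and F. Trinca, \emph{On the stability of minimal submanifolds in conformal spheres}, arXiv:2211.01106.

\bibitem{GKR74} K. Grove, H. Karcher and E.~A. Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. \textbf{211} (1974), 7--21.

\bibitem{HanWen} X. Han and Y. Wen, \emph{The stability of Yang--Mills connections on $\delta$-pinched manifolds}, arXiv:2602.15666.

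\bibitem{How85} R. Howard, \emph{The nonexistence of stable submanifolds, varifolds, and harmonic maps in sufficiently pinched simply connected Riemannian manifolds}, Michigan Math. J. \textbf{32} (1985), 321--334.

\bibitem{HW15} R. Howard and S.~W. Wei, \emph{On the existence and nonexistence of stable submanifolds and currents in positively curved manifolds and the topology of submanifolds in Euclidean spaces}, in Geometry and Topology of Submanifolds and Currents, Contemp. Math. \textbf{646}, Amer. Math. Soc., 2015.

\bibitem{HuWei03} Z.-J. Hu and G.-X. Wei, \emph{On the nonexistence of stable minimal submanifolds and the Lawson--Simons conjecture}, Colloq. Math. \textbf{96} (2003), 213--223.

\bibitem{Kar70} H. Karcher, \emph{A short proof of Berger's curvature tensor estimates}, Proc. Amer. Math. Soc. \textbf{26} (1970), 642--644.

\bibitem{Kli61} W. Klingenberg, \emph{\"Uber Riemannsche Mannigfaltigkeiten mit positiver Kr\"ummung}, Comment. Math. Helv. \textbf{35} (1961), 47--54.

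\bibitem{KS80} W. Klingenberg and T. Sakai, \emph{Injectivity radius estimate for $\frac14$-pinched manifolds}, Arch. Math. \textbf{34} (1980), 371--376.

\bibitem{LS73} H.~B. Lawson, Jr. and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. \textbf{98} (1973), 427--450.

\bibitem{MM88} M.~J. Micallef and J.~D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. \textbf{127} (1988), 199--227.

\bibitem{Oka88} T. Okayasu, \emph{Pinching and nonexistence of stable harmonic maps}, T\^ohoku Math. J. \textbf{40} (1988), 213--220.

\bibitem{Oka89} T. Okayasu, \emph{On the instability of minimal submanifolds in Riemannian manifolds of positive curvature}, Math. Z. \textbf{201} (1989), 33--44.

\bibitem{Ruh71} E.~A. Ruh, \emph{Curvature and differentiable structure on spheres}, Comment. Math. Helv. \textbf{46} (1971), 127--136.

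\bibitem{SX00} Y.-B. Shen and H.-Q. Xu, \emph{On the nonexistence of stable minimal submanifolds in positively pinched Riemannian manifolds}, in Geometry and Topology of Submanifolds X, World Scientific, 2000.

\bibitem{Sim68} J. Simons, \emph{Minimal varieties in riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\end{thebibliography}

\end{document}
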